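\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}{Corollary}
\newtheorem{question}{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{question*}{Questions}
\newtheorem*{thm*}{Theorem}
\newtheorem*{warn}{Warning}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\dist}{\operatorname{dist}}

\title{Anosov flows and random surface bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that there are closed hyperbolic three-manifolds which fiber over the circle and carry no Anosov flow. They exist in every fiber genus $g\geq 2$ and they are common: the mapping torus of a long random word in the mapping class group is such a manifold with asymptotic probability at least $1/4$. The flows are not assumed to be transitive or to have orientable foliations. The proof uses the Liouville structure on $\R\times M$ associated with an Anosov flow to produce periodic orbits of the monodromy in a prescribed integral homology class, and then excludes these orbits by a winding number estimate.
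\end{abstract}

\tableofcontents

\section{Introduction}

In this article, $\Sigma$ is a closed, connected, oriented surface of genus $g\geq 2$, and $M_\varphi$ is the mapping torus of a mapping class $\varphi\in\Mod(\Sigma)$. Anosov flows need not be transitive, and their strong bundles $E^s$ and $E^u$ need not be orientable. When both bundles are oriented, we call the flow \textbf{oriented}. The Anosov condition is $\mathcal C^1$-open, so we lose nothing by taking all flows to be smooth.

\medskip

It is a long-standing problem to decide which closed $3$-manifolds carry an Anosov flow; see the survey~\cite{Pot25}. A hyperbolic $3$-manifold is now known to carry only finitely many up to orbit equivalence~\cite{BC26,GL26}, but there are few ways to prove that it carries none. The first examples came from manifolds without Reebless foliations~\cite{RSS03,CD03}. Later, Yu~\cite{Yu23} excluded Anosov flows on the non-integral surgeries on the figure-eight knot. All these manifolds are rational homology spheres.

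Fibered hyperbolic manifolds escape the classical obstructions. They have taut foliations and pseudo-Anosov flows, and their fundamental groups are left-orderable and grow exponentially. Moreover, B\'eguin, Bonatti, Ma and Yu~\cite{BBMY26} showed that every element of some finite index subgroup of $\Sp(2g,\Z)$ is induced by a mapping class whose mapping torus has an Anosov flow. The following questions arise in this circle of problems (compare~\cite{Pot25,BBMY26}).

\begin{question*} \leavevmode
\begin{enumerate}
\item[(1)] Does every closed fibered hyperbolic $3$-manifold carry an Anosov flow?
\item[(2)] Do all of its cyclic covers of large enough degree carry one?
\item[(3)] Does a random fibered hyperbolic $3$-manifold carry one, with probability tending to $1$?
\end{enumerate}
\end{question*}

We answer all three negatively, in every genus.

\begin{thmintro}\label{thm:A}
For every $g\geq2$, there is a pseudo-Anosov class $\varphi\in\Mod(\Sigma)$ such that the hyperbolic manifold $M_{\varphi^k}$ carries no Anosov flow whenever $k\geq1$ is coprime to the order of $\Sp(2g,\F_2)$.
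\end{thmintro}

To our knowledge, these are the first closed hyperbolic $3$-manifolds with positive first Betti number that are shown to have no Anosov flow.

Theorem~\ref{thm:A} follows from a statement about random monodromies. Let $X$ generate an Anosov flow on $M_\varphi$. If $E^s$ is orientable along the fiber, then the splitting $\langle X\rangle\oplus E^s\oplus E^u$ gives a framing of $TM_\varphi$ along the fiber, hence a spin structure on $\Sigma$. We say that the flow is \textbf{odd} if $E^s$ is orientable along the fiber and this spin structure has Arf invariant $1$. In that case $\varphi$ fixes an odd spin structure (Lemma~\ref{lem:marking}).

Let $\mu$ be a probability measure on $\Mod(\Sigma)$ whose support is finite, contains the identity, and generates $\Mod(\Sigma)$ as a semigroup. Let $\varphi_n=u_n\cdots u_1$, where the $u_i$ are independent with law $\mu$.

\begin{thmintro}\label{thm:B}
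With probability tending to $1$ as $n\to\infty$, the following holds: for every $k\geq1$, every Anosov flow on $M_{\varphi_n^k}$ is odd.
\end{thmintro}

\begin{corintro}\label{cor}
For every $g\geq 2$,
$$\liminf_{n\to\infty}\ \mathbb P\big(M_{\varphi_n}\text{ is hyperbolic and carries no Anosov flow}\big)\geq\frac14 .$$
\end{corintro}

Our starting point is the symplectic description of Anosov flows due to Mitsumatsu~\cite{Mit95} and Hozoori~\cite{Hoz24}, in the form given by Massoni.

\begin{thm*}[{\cite[Theorem 1 and Section 3]{Mas22}}]
Let $X$ generate an oriented Anosov flow on a closed oriented $3$-manifold $N$. There are contact forms $\alpha_-,\alpha_+$ vanishing on $X$ such that
$$\lambda=e^{-s}\alpha_-+e^{s}\alpha_+$$
is a positively oriented Liouville form on $\R_s\times N$. The plane fields $\ker\alpha_\pm$ are transverse to each other and to the weak stable and weak unstable bundles.
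\end{thm*}

Because $d\lambda$ is exact, it can be deformed so that its cohomology class points in any prescribed direction. We use this freedom to solve the Seiberg--Witten equations on $N$ for \emph{every} closed perturbation. On a mapping torus, a theorem of Taubes converts these solutions into periodic orbits of the monodromy. The outcome can be stated without gauge theory.

\begin{thmintro}\label{thm:C}
Let $f$ be an area-preserving diffeomorphism of a closed, connected, oriented surface $S$ of genus $h\geq2$. Assume that the mapping torus of $f$ carries an oriented Anosov flow $\Phi$. Then there are an $f$-invariant set $D\subset S$ of at most $h-1$ points and a nowhere vanishing vector field $\zeta$ on $S\setminus D$ such that
\begin{itemize}
\item $\zeta$ has even negative index at each point of $D$,
\item $f_*\zeta$ is homotopic to $\zeta$ through nowhere vanishing vector fields on $S\setminus D$,
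\item $\zeta$ and $\Phi$ induce the same spin structure on $S$.
\end{itemize}
\end{thmintro}

If this spin structure is even, then $S$ has a system of $h$ disjoint curves along which $\zeta$ has odd winding number. There are more curves than points in $D$, and we deduce that a long multitwist about these curves makes some winding number jump by a large amount. On the other hand, the winding numbers follow the linear action of the monodromy on $H^1(S;\R)$ up to bounded errors. For a random word this action is hyperbolic, which keeps them small. In short:

\bigskip
\noindent\fbox{\parbox{\dimexpr\linewidth-3\fboxsep}{An Anosov flow provides at most $h-1$ periodic points, while a long multitwist adapted to an even spin structure needs one in each of its $h$ annuli.}}
\bigskip

Several ideas in the proof come from earlier work. Placing $[-1,1]\times N$ inside a closed symplectic manifold to obtain a non-vanishing theorem is the method of Kronheimer and Mrowka for taut foliations~\cite{KM04,KM07}. The correspondence between monopoles and periodic orbits of surface maps is due to Lee and Taubes~\cite{LT12}, and Liu~\cite{Liu24} has used Floer homology of fibered manifolds to restrict the real Euler classes of fillable contact structures. Our obstruction lies instead in the torsion of $H^2(N;\Z)$. The use of a hyperbolic action on homology to control a nonlinear map goes back to Franks~\cite{Fra70}.

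\begin{warn}
We do \textbf{not} exclude odd flows. Every mapping class has a power that fixes all spin structures, so our results do not decide whether every closed hyperbolic $3$-manifold has a finite cover with an Anosov flow.
\end{warn}

\begin{question}
Does the probability in Corollary~\ref{cor} tend to $1$?
\end{question}

\section{From Anosov flows to periodic orbits}

\subsection{Preliminary definitions}

Let $S$ be a closed, connected, oriented surface of genus $h\geq 2$.

\begin{defn}
A \textbf{saddle field} on $S$ is a continuous nowhere vanishing vector field $\zeta$, defined on the complement of a finite set $D$, whose index at each point of $D$ is even and negative.
\end{defn}

By the Poincar\'e--Hopf theorem, the absolute values of the indices add up to $2h-2$. In particular, $|D|\leq h-1$.

For a smooth oriented simple closed curve $\gamma$, the \textbf{winding number} $W_\zeta(\gamma)\in\Z$ is the number of turns of $\dot\gamma$ relative to $\zeta$. If $\gamma$ meets $D$, we first push it slightly to its left. This number is unchanged by homotopies of $\zeta$ on $S\setminus D$, and $W_{f_*\zeta}(f\gamma)=W_\zeta(\gamma)$ for orientation-preserving diffeomorphisms $f$.

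Following Johnson~\cite{Joh80}, we identify spin structures on $S$ with quadratic refinements $q:H_1(S;\F_2)\to\F_2$ of the intersection form. A spin structure is \textbf{even} or \textbf{odd} according to the Arf invariant of $q$. A saddle field trivializes $T(S\setminus D)$. Since its indices are even, the resulting spin structure extends to a spin structure $q_\zeta$ on $S$, and
\begin{equation}\label{eq:johnson}
q_\zeta([\gamma])=W_\zeta(\gamma)+1 \pmod 2
\end{equation}
for every simple closed curve $\gamma$.

An oriented Anosov flow $\Phi$ on an oriented $3$-manifold $N$ has a positive framing $(X,e_s,e_u)$ with $e_s\in E^s$ and $e_u\in E^u$. We write $\theta_\Phi$ for the spin structure of this framing and $\mathfrak s_\Phi$ for the associated $\mathrm{spin}^c$ structure. Reversing both $e_s$ and $e_u$ rotates the framing by a constant matrix, so it does not change $\theta_\Phi$.

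\subsection{From Liouville pairs to monopoles}

On an oriented Riemannian $4$-manifold with a $\mathrm{spin}^c$ structure, the Seiberg--Witten equations perturbed by a real $2$-form $\eta$ are
\begin{equation}\label{eq:SW}
D_A\psi=0,\qquad F_A^+=Q(\psi)+i\eta^+,
\end{equation}
where $Q$ is the usual quadratic term. Given a metric, a $\mathrm{spin}^c$ structure $\mathfrak s$ and a closed $2$-form $\eta$ on $N$, an \textbf{$\eta$-monopole} on $(N,\mathfrak s)$ is a solution of~\eqref{eq:SW} on $\R\times N$ that is pulled back from $N$. We use three standard results.

\begin{enumerate}
\item[(F1)] A compact symplectic $4$-manifold with weakly convex, possibly disconnected, boundary embeds symplectically in a closed symplectic $4$-manifold~\cite{Eli04,Etn04}. One can arrange that $b^+\geq2$; see~\cite{KM04}.
\item[(F2)] On a closed symplectic $4$-manifold with $b^+\geq 2$, the canonical $\mathrm{spin}^c$ structure has Seiberg--Witten invariant $\pm1$~\cite{Tau94}.
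\item[(F3)] Let $N$ be a separating hypersurface in a closed oriented $4$-manifold $Z$ with $b^+\geq2$, and let $\mathfrak s$ have non-zero Seiberg--Witten invariant. Let $\eta$ be a closed $2$-form on $N$ whose real cohomology class extends to $Z$. Then $(N,\mathfrak s|_N)$ has an $\eta$-monopole for every metric on $N$.
\end{enumerate}

Statement (F3) is the neck-stretching argument of~\cite{KM94}; the energy identity and compactness theorem with closed perturbations are in~\cite[Sections 4, 5 and 29]{KM07}. We recall where the hypothesis on $\eta$ enters. Insert a neck $[-T,T]\times N$, and extend $\eta$ to a closed form that does not depend on $T$ outside the neck. Equations~\eqref{eq:SW} have a solution for each $T$. Its energy is a cohomological constant, and the contribution of the two outer pieces is bounded below. Hence the perturbed Chern--Simons--Dirac functional drops by a bounded amount along the neck. On some segment of unit length the drop is $O(1/T)$, and a subsequence of the solutions on these segments converges, up to gauge, to a monopole.

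\begin{prop}\label{prop:monopole}
Let $\Phi$ be an oriented Anosov flow on a closed, connected, oriented $3$-manifold $N$. For every metric and every closed $2$-form $\eta$ on $N$, there is an $\eta$-monopole on $(N,\mathfrak s_\Phi)$.
\end{prop}

\begin{proof}
Let $\lambda=e^{-s}\alpha_-+e^s\alpha_+$ be as in the Introduction. For large $s_0$, the manifold $V=[-s_0,s_0]\times N$ is a Liouville domain. For small $\epsilon>0$, the form $d\lambda+\epsilon\eta$ is symplectic on $V$ and positive on the contact planes of $\partial V$. By (F1), it extends to a symplectic form $\omega$ on a closed manifold $Z$ with $b^+\geq2$, obtained by capping the two boundary components. The class $\epsilon^{-1}[\omega]$ restricts to $[\eta]$ on $N=\{0\}\times N$. By (F2) and (F3), there is an $\eta$-monopole for the restriction $\mathfrak s$ of the canonical $\mathrm{spin}^c$ structure.

It remains to identify $\mathfrak s$, and for this we may let $\epsilon$ go to $0$. For a compatible almost complex structure $J$, $\mathfrak s$ is the $\mathrm{spin}^c$ structure of the plane field $TN\cap JTN$. This plane field is the kernel of $(\iota_\nu d\lambda)|_{TN}$, where $\nu$ is the unit normal. Moving $\nu$ linearly to $\partial_s$ deforms it to $\ker(\alpha_+-\alpha_-)$. Since $\alpha_\pm$ are pointwise independent, it is further homotopic to $\ker\alpha_+$. The latter contains $X$ and is transverse to $\langle X,e_s\rangle$, so it is homotopic to $\langle X,e_u\rangle$. With either orientation, a plane field spanned by two vectors of a framing defines the $\mathrm{spin}^c$ structure of that framing. Thus $\mathfrak s=\mathfrak s_\Phi$.
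\end{proof}

\subsection{From monopoles to periodic orbits}

Let $(Z,\omega_0)$ be a closed symplectic $4$-manifold with a compatible almost complex structure $J$, the associated metric, and canonical bundle $K$. Each line bundle $E$ determines a $\mathrm{spin}^c$ structure with positive spinor bundle $E\otimes(\mathbb C\oplus K^{-1})$. Let $\psi_0$ be the unit section of the summand $\mathbb C$, and let $A_0$ be the unique connection on $K^{-1}$ with $D_{A_0}\psi_0=0$.

\begin{thm}[{Taubes~\cite[Theorem 1.3]{Tau96}}]\label{thm:taubes}
Assume that the equations
$$D_A\psi=0,\qquad F_A^+=Q(\psi)+F_{A_0}^+-ir\omega_0$$
in the $\mathrm{spin}^c$ structure determined by $E$ have solutions for a sequence of values $r\to+\infty$. Then the Poincar\'e dual of $c_1(E)$ in $H_2(Z;\Z)$ is represented by a $J$-holomorphic map from a closed, possibly disconnected, Riemann surface.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
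Let $N$ be the quotient of $S\times\R$ by $(x,t+1)\sim(f(x),t)$. The area form induces a closed $2$-form $\Omega$ on $N$, whose kernel is spanned by $R=\partial_t$. We orient $N$ by $dt\wedge\Omega$. Choose a metric for which $R$ is the unit normal to the vertical bundle $T^v=\ker dt$ and $\Omega$ is the area form on $T^v$.

On $S^1_s\times N$, the form $\omega_0=ds\wedge dt+\Omega$ is symplectic and compatible with the product metric, and $\omega_0=2\Omega^+$. The almost complex structure $J$ preserves $T^v$ and sends $\partial_s$ to $R$. Therefore $K$ is the pullback of $(T^v)^*$. Since $TN=\langle R\rangle\oplus T^v$, the spin structure $\theta_\Phi$ amounts to a line bundle $L\to N$ with an isomorphism $L^2\cong (T^v)^*$. Its spinor bundle is $L\otimes(\mathbb C\oplus T^v)$.

\medskip
\textit{Step 1: $A_0$ is pulled back from $N$.} View $\psi_0$ as a section of $\mathbb C\oplus T^v$ over $N$. For any unitary connection $B$ on $T^v$, the function $\operatorname{Im}\langle D_B\psi_0,\psi_0\rangle$ is a constant multiple of $\operatorname{div}R$, which vanishes. Clifford multiplication $b\mapsto ib\cdot\psi_0$ maps $T^*N$ isomorphically onto the spinors $\psi$ with $\operatorname{Im}\langle\psi,\psi_0\rangle=0$. We can therefore correct $B$ so that $D_B\psi_0=0$. By uniqueness, its pullback is $A_0$.

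\medskip
\textit{Step 2: periodic orbits.} Apply Proposition~\ref{prop:monopole} to the closed forms
$$\eta_r=-iF_{A_0}-2r\Omega .$$
The resulting monopoles pull back to solutions of the equations of Theorem~\ref{thm:taubes} on $S^1\times N$, with $E=L$, for every $r$. We obtain a $J$-holomorphic curve $C$ dual to $c_1(L)$. Both $c_1(L)$ and $[\Omega]$ come from the $3$-manifold $N$, so $\int_C\Omega=0$. The form $\Omega$ is non-negative on complex lines, and the only complex line on which it vanishes is $\langle\partial_s,R\rangle$. Hence each non-constant component of $C$ covers a torus $S^1\times\gamma$, where $\gamma$ is a closed orbit of $R$. By the K\"unneth formula, there are distinct closed orbits $\gamma_j$ and integers $m_j\geq1$ such that
\begin{equation}\label{eq:class}
\textstyle\sum_j m_j[\gamma_j]=\mathrm{PD}\,c_1(L)\quad\text{in } H_1(N;\Z).
\end{equation}

\textit{Step 3: the saddle field.} By~\eqref{eq:class}, $L$ has a continuous section which vanishes exactly on $\Gamma=\bigcup\gamma_j$ and has degree $m_j$ around $\gamma_j$. Its square is a section of $(T^v)^*$. The dual of this square is a nowhere vanishing vertical vector field on $N\setminus\Gamma$, of index $-2m_j$ around $\gamma_j$.

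The preimage of $\Gamma$ in $S\times\R$ is $D\times\R$ for a finite $f$-invariant set $D$. Our vector field thus gives a path of saddle fields $\zeta_t$ on $S\setminus D$ with $f_*\zeta_1=\zeta_0$. The dual of $\zeta_0$ is the square of a section of $L$, so $q_{\zeta_0}$ is the restriction of $\theta_\Phi$ to the fiber. We take $\zeta=\zeta_0$.
\end{proof}

\begin{rem}
It is important that~\eqref{eq:class} holds over $\Z$. Steps 1 and 2 recover the part of the correspondence of~\cite{LT12} that we need. No non-degeneracy of $f$ is required.
\end{rem}

\subsection{Non-orientable flows}

The behavior of a general Anosov flow along the fiber is recorded by a finite amount of data.

\begin{defn}
A \textbf{marking} of $\Sigma$ is a pair $\sigma=(\kappa,\chi)$, where $\kappa$ is a spin structure and $\chi\in H^1(\Sigma;\Z/4)$. Let $p:\Sigma_\sigma\to\Sigma$ be the connected cover, of degree $1$ or $2$, defined by the kernel of $\chi$ mod $2$. The class $p^*\chi$ takes values in $2\Z/4\Z$, so we can define a spin structure on $\Sigma_\sigma$ by
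$$q_\sigma=p^*\kappa+\tfrac12p^*\chi .$$
The marking is \textbf{admissible} if $p$ has degree $2$, or if $p$ has degree $1$ and $q_\sigma$ is even.
\end{defn}

The group $\Mod(\Sigma)$ acts by pushforward on the finite set $\mathcal S$ of admissible markings. An orientation-preserving diffeomorphism $f$ of $\Sigma$ has one or two lifts $\Sigma_\sigma\to\Sigma_{f\sigma}$. They send $q_\sigma$ to $q_{f\sigma}$ and commute with the deck transformations.

\begin{lem}\label{lem:marking}
An Anosov flow $\Phi$ on $M_\varphi$ gives rise to a $\varphi$-invariant marking $\sigma$ with the following properties.
\begin{enumerate}
\item[(1)] If $\Phi$ is odd, then $q_\sigma$ is an odd $\varphi$-invariant spin structure on $\Sigma$. Otherwise, $\sigma$ is admissible.
\item[(2)] Let $\hat f:\Sigma_\sigma\to\Sigma_\sigma$ be a lift of any area-preserving representative of $\varphi$. There is a saddle field $\zeta$ on $\Sigma_\sigma$ with $q_\zeta=q_\sigma$, whose singular set and homotopy class are preserved by $\hat f^{\,2}$.
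\end{enumerate}
\end{lem}

\begin{proof}
Choose a continuous metric on $M_\varphi$ for which the Anosov splitting is orthogonal and $|X|=1$, and a positive orthonormal framing $F_0$. At each point there are exactly two positive orthonormal frames $(X,e_s,e_u)$. They differ by $\iota=\operatorname{diag}(1,-1,-1)$. Comparing them with $F_0$ defines a map
$$G:M_\varphi\longrightarrow \mathrm{SO}(3)/\langle\iota\rangle=\mathrm{SU}(2)/(\Z/4),$$
and hence a homomorphism $G_*:\pi_1(M_\varphi)\to\Z/4$. Let $\kappa$ and $\chi$ be the restrictions to $\Sigma$ of the spin structure of $F_0$ and of $G_*$. Both extend over $M_\varphi$, so both are $\varphi$-invariant.

The reduction of $G_*$ mod $2$ is $w_1(E^s)$. Wherever this class vanishes, $G$ lifts to $\mathrm{SO}(3)$, and the spin structures of $(X,e_s,e_u)$ and $F_0$ differ by $\frac12G_*$. This proves (1).

On the mapping torus of $\hat f$, the pullback of $w_1(E^s)$ vanishes on the fiber, so it comes from the base circle. It therefore vanishes on the mapping torus of $\hat f^{\,2}$. There, $\Phi$ lifts to an oriented Anosov flow which induces $q_\sigma$ on the fiber. Now (2) follows from Theorem~\ref{thm:C}.
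\end{proof}

\section{Winding numbers and Dehn twists}

\subsection{Adapted cut systems}

A \textbf{cut system} on a surface of genus $h$ consists of $h$ disjoint simple closed curves with connected complement.

\begin{lem}\label{lem:cut}
Let $\sigma=(\kappa,\chi)$ be admissible. There is a cut system $c_1,\dots,c_g$ on $\Sigma$ whose preimage is a cut system on $\Sigma_\sigma$, and such that $q_\sigma$ vanishes on each component of this preimage.
\end{lem}

\begin{proof}
The maps $\Mod(\Sigma)\to\Sp(2g,\Z)\to\Sp(2g,\F_2)$ are onto. In particular, every basis of a Lagrangian direct summand of $H_1(\Sigma;\Z)$, or of a Lagrangian subspace of $H_1(\Sigma;\F_2)$, is realized by a cut system. An even quadratic form vanishes on some Lagrangian subspace, which settles the case $\Sigma_\sigma=\Sigma$.

Assume that $p$ has degree $2$, and let $c$ be a simple closed curve on $\Sigma$. Represent $\kappa$ by a vector field with even indices, and apply~\eqref{eq:johnson}, which holds for any such field, to its lift.
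\begin{itemize}
\item If $\chi(c)$ is odd, then $\hat c=p^{-1}(c)$ is connected and has even winding number. Hence $p^*\kappa(\hat c)=1$. Also $p^*\chi(\hat c)=2$, so $q_\sigma(\hat c)=0$.
\item If $\chi(c)$ is even, then $c$ has two lifts. On each of them, $q_\sigma$ takes the value $\epsilon(c)=\kappa(c)+\frac12\chi(c)$.
\end{itemize}
Choose a basis $c_1,\dots,c_g$ of a Lagrangian summand of $H_1(\Sigma;\Z)$ with $\chi(c_g)$ odd and $\chi(c_j)$ even for $j<g$. We have $\epsilon(c_j+2c_g)=\epsilon(c_j)+1$. After replacing some of the $c_j$ by $c_j+2c_g$, we may assume that $\epsilon(c_j)=0$ for all $j<g$. Realize this basis by a cut system. Its preimage has $2g-1$ components, and $2g-1$ is the genus of $\Sigma_\sigma$. The complement of the preimage is connected, because the cover is non-trivial along a parallel copy of $c_g$.
\end{proof}

We fix an area form on $\Sigma$. For each $\sigma\in\mathcal S$, with $\Sigma_\sigma$ of genus $h$, we fix the following data once and for all.
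\begin{itemize}
\item Disjoint closed annuli around the curves of Lemma~\ref{lem:cut}. Their preimage consists of annuli $U_1,\dots,U_h\subset\Sigma_\sigma$.
\item An area-preserving diffeomorphism $T_\sigma$ of $\Sigma$, supported in the interiors of these annuli, which is the fourth power of a Dehn twist in each. It fixes $\sigma$. It has a lift $\hat T_\sigma$ supported in $\bigcup U_j$, which twists $d_j\in\{2,4\}$ times in $U_j$.
\item A boundary curve $a_j$ of each $U_j$, and a simple closed curve $b_j$ which crosses $U_j$ once and misses the other annuli. We orient them so that $[\hat T_\sigma^{-1}b_j]=[b_j]+d_j[a_j]$.
\end{itemize}
The curves $a_j,b_j$ form a basis of $H_1(\Sigma_\sigma;\Z)$. On $H_\sigma=H^1(\Sigma_\sigma;\R)$ we define a norm and a seminorm by
$$|v|=\max_j\max\{|v(a_j)|,|v(b_j)|\},\qquad |v|_a=\max_j|v(a_j)|.$$
The subspace $\Lambda_\sigma=\{v:|v|_a=0\}$ is Lagrangian and invariant under deck transformations.

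\subsection{Winding vectors}

\begin{defn}
The \textbf{winding vector} of a saddle field $\zeta$ on $\Sigma_\sigma$ is the class $v(\zeta)\in H_\sigma$ which takes the values $W_\zeta(a_j)$ on $a_j$ and $W_\zeta(b_j)$ on $b_j$.
\end{defn}

Winding vectors transform linearly, up to an error that does not depend on the saddle field.

\begin{lem}\label{lem:quasi}
Let $\hat f:\Sigma_\sigma\to\Sigma_{\sigma'}$ be an orientation-preserving diffeomorphism. There is a constant $C(\hat f)$ such that every saddle field $\zeta$ on $\Sigma_\sigma$ satisfies
$$\big|v(\hat f_*\zeta)-\hat f_*v(\zeta)\big|\leq C(\hat f).$$
\end{lem}

\begin{proof}
Let $\gamma_1,\dots,\gamma_r$ be oriented simple closed curves with $\sum n_j[\gamma_j]=0$ for some integers $n_j$. We claim that $\sum n_jW_\zeta(\gamma_j)$ is bounded independently of $\zeta$.

By Poincar\'e--Hopf, the winding numbers of two disjoint parallel curves differ by at most $2h-2$. A curve and a $\mathcal C^1$-small perturbation of it are both parallel to, and disjoint from, a common third curve. We may therefore assume that the $\gamma_j$ are in general position. Then $\sum n_j\gamma_j$ bounds a $2$-chain, with an integer multiplicity $m$ on each of the finitely many complementary regions. Small push-offs of the curves do not change these multiplicities. Fix a saddle field $\zeta_0$. Counting the turns of $\zeta$ relative to $\zeta_0$ along the boundary of the chain gives
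$$\Big|\sum_j n_j\big(W_\zeta(\gamma_j)-W_{\zeta_0}(\gamma_j)\big)\Big|=\Big|\sum_x m(x)\big(\operatorname{ind}_x\zeta-\operatorname{ind}_x\zeta_0\big)\Big|\leq(4h-4)\max|m|.$$
This proves the claim.

For a basis curve $\gamma$ of $\Sigma_{\sigma'}$, the class $v(\hat f_*\zeta)-\hat f_*v(\zeta)$ takes the value $W_\zeta(\hat f^{-1}\gamma)-v(\zeta)([\hat f^{-1}\gamma])$ on $\gamma$. We apply the claim to the relation expressing $[\hat f^{-1}\gamma]$ in the basis $a_j,b_j$.
\end{proof}

The next lemma is where the bound $|D|\leq h-1$ is used.

\begin{lem}\label{lem:jump}
There is a constant $c>0$ with the following property. Let $\sigma\in\mathcal S$, let $\zeta$ be a saddle field on $\Sigma_\sigma$ with $q_\zeta=q_\sigma$, and let $m\geq1$. Set $v^-=v(\zeta)$ and $v^+=v\big((\hat T_\sigma^m)_*\zeta\big)$. Then $|v^+|_a=|v^-|_a$, and
$$|v^+-v^-|\geq c\,m\,\big(1+|v^-|_a\big).$$
\end{lem}

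\begin{proof}
The map $\hat T_\sigma$ is the identity near $a_j$. Hence all the fields $(\hat T_\sigma^l)_*\zeta$ have the same winding number $x_j$ along $a_j$. This gives the first assertion.

Let $C_0=\max_{\sigma}C(\hat T_\sigma)$. By Lemma~\ref{lem:quasi}, each application of $\hat T_\sigma$ changes the winding number along $b_j$ by $d_jx_j$, up to an error of at most $C_0$. Summing over $m$ steps,
\begin{equation}\label{eq:jump1}
|v^+-v^-|\geq m\big(|v^-|_a-C_0\big).
\end{equation}

There are $h$ disjoint annuli and $\zeta$ has at most $h-1$ singular points, so some $U_j$ contains none. The curve $\hat T_\sigma^{-m}b_j$ agrees with $b_j$ outside $U_j$, and it goes $md_j$ more times around $U_j$. Since $\zeta$ is non-singular on $U_j$, the twist formula for winding numbers~\cite{Chi72,HJ89} holds with no error:
$$v^+(b_j)-v^-(b_j)=W_\zeta(\hat T_\sigma^{-m}b_j)-W_\zeta(b_j)=md_jx_j .$$
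We have $q_\zeta(a_j)=0$, so $x_j$ is odd by~\eqref{eq:johnson}. Therefore
\begin{equation}\label{eq:jump2}
|v^+-v^-|\geq m .
\end{equation}
Finally, $\max\{1,x-C_0\}\geq(1+x)/(C_0+2)$ for all $x\geq0$. The lemma follows from~\eqref{eq:jump1} and~\eqref{eq:jump2}, with $c=1/(C_0+2)$.
\end{proof}

\section{Random mapping tori}

Let $\mathcal U$ be the support of $\mu$; we call its elements \textbf{letters}. For each letter $u$, choose an area-preserving representative $f_u$, and for each $\sigma\in\mathcal S$ a lift $\Sigma_\sigma\to\Sigma_{u\sigma}$ of $f_u$. These lifts induce an invertible linear map $A(u)$ of
$$H=\bigoplus_{\sigma\in\mathcal S}H_\sigma$$
which sends $H_\sigma$ to $H_{u\sigma}$. We give $H$ the maximum of the norms of its summands. Let $(u_i)_{i\in\Z}$ be independent letters of law $\mu$, and write
$$P_{i,j}=A(u_j)\cdots A(u_{i+1})\qquad(i\leq j).$$

\subsection{Hyperbolicity on cohomology}

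We need the following consequence of the work of Furstenberg, Guivarc'h--Raugi and Gol'dsheid--Margulis.

\begin{thm}[\cite{GR85,GM89}; see also~\cite{BQ16}]\label{thm:GM}
Let $B_1,B_2,\dots$ be independent, identically distributed elements of $\Sp(2d,\R)$ with $\mathbb E\log\|B_1\|<\infty$. Assume that the support of their law generates a Zariski dense semigroup. Then the Lyapunov exponents of $B_n\cdots B_1$ are simple, hence non-zero. The space of exponentially contracted vectors is Lagrangian, and it is almost surely transverse to any given Lagrangian subspace.
\end{thm}

Let $\mathcal E^s_i\subset H$ be the space of vectors contracted exponentially by $P_{i,j}$ as $j\to+\infty$. Let $\mathcal E^u_i$ be the space of those contracted exponentially by $P_{j,i}^{-1}$ as $j\to-\infty$. Note that $\mathcal E^s_i$ depends only on $(u_j)_{j>i}$, and $\mathcal E^u_i$ only on $(u_j)_{j\leq i}$.

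\begin{lem}\label{lem:hyp}
The cocycle $P_{i,j}$ has no zero Lyapunov exponent. Almost surely, $H=\mathcal E^s_0\oplus\mathcal E^u_0$, and
$$\mathcal E^s_0\cap\Lambda_\sigma=\mathcal E^u_0\cap\Lambda_\sigma=0\qquad\text{for all }\sigma\in\mathcal S.$$
\end{lem}

\begin{proof}
Fix $\sigma$, and cut the sequence $u_1,u_2,\dots$ at the times $i$ for which $\varphi_i\sigma=\sigma$. The process $\varphi_i\sigma$ is an irreducible Markov chain on the finite orbit of $\sigma$. Hence the resulting words are independent and identically distributed, and their length has finite expectation. They act symplectically on $H_\sigma$. They preserve the splitting $H_\sigma=H^+\oplus H^-$ into eigenspaces of the deck involution, where $H^-=0$ if the cover is trivial. Every element of the finite index subgroup $\operatorname{Stab}(\sigma)\subset\Mod(\Sigma)$ is represented by a concatenation of such words.

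We check that the semigroups induced on $H^+$ and on $H^-$ are Zariski dense. On $H^+\cong H^1(\Sigma;\R)$, we obtain a finite index subgroup of $\Sp(2g,\Z)$, which is Zariski dense. If the cover is non-trivial, choose a subsurface $\Sigma'\subset\Sigma$ of genus $g-1$, with one boundary component, over which it is trivial. Taking the difference of the two lifts of a cycle identifies $H_1(\Sigma';\R)$ with $H^-$. Mapping classes supported in $\Sigma'$ induce all of $\Sp(2g-2,\Z)$ on this space, and changing the lift only changes the sign of the action. So our semigroup contains, up to signs, a finite index subgroup of $\Sp(2g-2,\Z)$. Its Zariski closure is then a subgroup of index at most $2$ in $\Sp(H^-)$, hence the whole group.

Theorem~\ref{thm:GM} now applies to $H^+$ and to $H^-$. The cutting times have positive density, so no non-zero vector of $H_\sigma$ has exponent zero. The growth rate of a vector of $H$ is the largest growth rate of its components. Thus $P_{i,j}$ has no zero exponent, and $H=\mathcal E^s_0\oplus\mathcal E^u_0$ by Oseledets' theorem.

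Being invariant under the deck involution, $\Lambda_\sigma$ is the sum of a Lagrangian of $H^+$ and a Lagrangian of $H^-$. Theorem~\ref{thm:GM} gives $\mathcal E^s_0\cap\Lambda_\sigma=0$. The same argument applied to $A(u_0)^{-1},A(u_{-1})^{-1},\dots$ gives $\mathcal E^u_0\cap\Lambda_\sigma=0$.
\end{proof}

\subsection{Periodic pseudo-orbits}

For $i\leq j$, let $\rho^-(i,j)$ and $\rho^+(i,j)$ be the norms of the induced maps
$$P_{i,j}:H/\mathcal E^u_i\to H/\mathcal E^u_j,\qquad P_{i,j}^{-1}:H/\mathcal E^s_j\to H/\mathcal E^s_i,$$
respectively. By Lemma~\ref{lem:hyp} and Oseledets' theorem, $\rho^\pm(0,l)$ and $\rho^\pm(-l,0)$ almost surely decay exponentially as $l\to\infty$. Hence the sums
$$K^-_i=\sum_{j\leq i}\rho^-(j,i),\qquad K^+_i=\sum_{j\geq i}\rho^+(i,j)$$
are almost surely finite. The first depends only on $(u_j)_{j\leq i}$, and the second only on $(u_j)_{j>i}$.

\begin{defn}
A \textbf{$(C,n)$-pseudo-orbit} is a bounded sequence $(v_i)_{i\in\Z}$ in $H$ such that $|v_i-A(u_{[i]})v_{i-1}|\leq C$ for all $i$, where $[i]\in\{1,\dots,n\}$ is congruent to $i$ modulo $n$.
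\end{defn}

\begin{lem}\label{lem:closing}
Fix $C>0$. With probability tending to $1$ as $n\to\infty$, every $(C,n)$-pseudo-orbit satisfies
$$\dist(v_i,\mathcal E^u_i)\leq1+CK^-_i,\qquad \dist(v_i,\mathcal E^s_i)\leq1+CK^+_i$$
for all $i\in[n/3,2n/3]$.
\end{lem}

\begin{proof}
Write $e_j=v_j-A(u_j)v_{j-1}$ for $1\leq j\leq n$. For $0\leq i\leq n$, we have
$$v_i=P_{0,i}v_0+\sum_{j=1}^iP_{j,i}e_j=P_{i,n}^{-1}v_n-\sum_{j=i+1}^nP_{i,j}^{-1}e_j .$$
Passing to the quotients gives
\begin{equation}\label{eq:dich}
\dist(v_i,\mathcal E^u_i)\leq\rho^-(0,i)|v_0|+CK_i^-,\qquad
\dist(v_i,\mathcal E^s_i)\leq\rho^+(i,n)|v_n|+CK_i^+ .
\end{equation}
Let $\delta_n$ be the largest of the numbers $\rho^-(0,i)$ for $n/3\leq i\leq n$ and $\rho^+(i,n)$ for $0\leq i\leq 2n/3$. By stationarity, $\delta_n\to0$ in probability. Set $b=\sup_{l\in\Z}|v_{ln}|<\infty$. In view of~\eqref{eq:dich}, it suffices to show that $\delta_nb\leq1$ on an event which does not depend on the pseudo-orbit and has probability tending to $1$.

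Let $\Theta_n\in(0,\infty]$ be the least constant such that
$$|v|\leq\Theta_n\big(\dist(v,\mathcal E^s_0)+\dist(v,\mathcal E^u_n)\big)\qquad\text{for all }v\in H.$$
The shift on $\mathcal U^\Z$ is mixing, so the law of $(\mathcal E^s_0,\mathcal E^u_n)$ converges to the product of the laws of $\mathcal E^s_0$ and $\mathcal E^u_0$. These two spaces are independent, so this product is the law of the pair $(\mathcal E^s_0,\mathcal E^u_0)$. It is carried by the open set of transverse pairs, on which the least constant above is finite and continuous. It follows that the sequence $\Theta_n$ is bounded in probability as $n\to\infty$.

Translating the indices of a pseudo-orbit by a multiple of $n$ gives another pseudo-orbit. We can thus apply~\eqref{eq:dich} to each $v_{ln}$ twice, once as the last term of a period and once as the first. This yields
$$b\leq\Theta_n\big(2\delta_nb+C(K_n^-+K_0^+)\big).$$
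The law of $K^-_n$ does not depend on $n$. Therefore, with probability tending to $1$,
$$4\Theta_n\delta_n\leq1\qquad\text{and}\qquad 2C\Theta_n\delta_n(K_n^-+K_0^+)\leq1 .$$
On this event $b\leq2C\Theta_n(K_n^-+K_0^+)$, and so $\delta_nb\leq1$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We proceed in four steps. The order in which the constants are chosen matters.

\medskip
\textit{Step 1: constants.} For each $\sigma\in\mathcal S$, choose a word $t_\sigma$ in the letters of $\mathcal U$ that represents the mapping class of $T_\sigma$. Represent each letter $u$ of $t_\sigma$ except the last by $f_u$. Represent the last letter by the area-preserving diffeomorphism that makes the composition exactly equal to $T_\sigma$. Together with the $f_u$, this gives a finite set of diffeomorphisms. Each is isotopic to some $f_u$, and we lift it to all the covers by lifting the isotopy. Its lifts then induce $A(u)$ on $H$. Let $C$ be the largest of the constants that Lemma~\ref{lem:quasi} assigns to these lifts.

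Say that a subspace $\mathcal E\subset H$ is \textbf{$B$-transverse} if
\begin{equation}\label{eq:transverse}
|v|\leq B\big(\dist(v,\mathcal E)+|v|_a\big)\qquad\text{for all }\sigma\in\mathcal S\text{ and }v\in H_\sigma .
\end{equation}
If $\mathcal E$ meets every $\Lambda_\sigma$ trivially, then it is $B$-transverse for some $B$. By Lemma~\ref{lem:hyp}, we can fix $B$ so that both events
$$\mathcal G^-_i=\{K_i^-\leq B,\ \mathcal E^u_i\text{ is $B$-transverse}\},\qquad
\mathcal G^+_i=\{K_i^+\leq B,\ \mathcal E^s_i\text{ is $B$-transverse}\}$$
have positive probability. Finally, with $c$ as in Lemma~\ref{lem:jump}, fix an even integer
\begin{equation}\label{eq:m}
m>2B(1+CB)/c .
\end{equation}
Let $\ell_\sigma$ be the length of the word $t_\sigma^m$.

\medskip
\textit{Step 2: a well-placed multitwist.} Call a time $i\geq0$ \textbf{good} for $\sigma_0\in\mathcal S$ if, writing $\sigma=\varphi_i\sigma_0$,
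\begin{itemize}
\item the event $\mathcal G_i^-$ holds,
\item the letters $u_{i+1},\dots,u_{i+\ell_\sigma}$ spell $t_\sigma^m$,
\item the event $\mathcal G^+_{i+\ell_\sigma}$ holds.
\end{itemize}
For $i=0$, these conditions involve disjoint sets of indices, so they hold simultaneously with positive probability. Consider the skew product on $\mathcal U^\Z\times\mathcal S$ which shifts the sequence and sends $\sigma$ to $u_1\sigma$. Over each $\Mod(\Sigma)$-orbit in $\mathcal S$, endowed with the uniform measure, it is the shift of an irreducible stationary Markov chain, so it is ergodic. By Birkhoff's theorem, the good times for each $\sigma_0$ almost surely have a positive density.

With probability tending to $1$, we therefore have both of the following: the conclusion of Lemma~\ref{lem:closing} holds, and every $\sigma_0\in\mathcal S$ has a good time $i$ with $[i,i+\ell_\sigma]\subset[n/3,2n/3]$. We assume this from now on.

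\medskip
\textit{Step 3: from a flow to a pseudo-orbit.} Suppose that for some $k\geq1$ there is an Anosov flow on $M_{\varphi_n^k}$ which is not odd. Lemma~\ref{lem:marking} gives a marking $\sigma_0\in\mathcal S$ fixed by $\varphi_n^k$. Choose a good time $i$ for $\sigma_0$ as in Step 2, and set $\sigma=\varphi_i\sigma_0$ and $\ell=\ell_\sigma$.

Represent $u_{i+1},\dots,u_{i+\ell}$ by $m$ copies of the diffeomorphisms chosen for $t_\sigma$ in Step 1. Represent every other letter $u_j$, $1\leq j\leq n$, by $f_{u_j}$. Extend this list to an $n$-periodic sequence $(F_j)_{j\in\Z}$. Define markings by $\sigma_j=u_{[j]}\sigma_{j-1}$, and let $\hat F_j:\Sigma_{\sigma_{j-1}}\to\Sigma_{\sigma_j}$ be the chosen lift of $F_j$. The sequences $(\sigma_j)$ and $(\hat F_j)$ are $kn$-periodic, and
$$\hat f=\hat F_{kn}\circ\dots\circ\hat F_1$$
lifts an area-preserving representative of $\varphi_n^k$.

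Let $\zeta_0$ be the saddle field given by Lemma~\ref{lem:marking}(2), and define $\zeta_j$ for all $j\in\Z$ by $\zeta_j=(\hat F_j)_*\zeta_{j-1}$. Then $q_{\zeta_j}=q_{\sigma_j}$. The winding vectors $v_j=v(\zeta_j)\in H_{\sigma_j}$ are $2kn$-periodic, because $\hat f^{\,2}$ preserves the homotopy class of $\zeta_0$. By the choice of $C$, they form a $(C,n)$-pseudo-orbit.

\medskip
\textit{Step 4: the contradiction.} Starting from $\Sigma_\sigma$, the composition of the lifts along one copy of $t_\sigma$ is a lift of $T_\sigma$. It equals $\hat T_\sigma$ up to a deck transformation. Since $m$ is even, $\zeta_{i+\ell}=(\hat T_\sigma^m)_*\zeta_i$. Lemma~\ref{lem:jump} shows that $|v_i|_a$ and $|v_{i+\ell}|_a$ have a common value $x$, and that
$$|v_{i+\ell}-v_i|\geq c\,m\,(1+x).$$
On the other hand, Lemma~\ref{lem:closing} and the events $\mathcal G_i^-$ and $\mathcal G^+_{i+\ell}$ give
$$\dist(v_i,\mathcal E^u_i)\leq1+CB,\qquad\dist(v_{i+\ell},\mathcal E^s_{i+\ell})\leq1+CB .$$
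By~\eqref{eq:transverse}, both $|v_i|$ and $|v_{i+\ell}|$ are at most $B(1+CB+x)$. Hence
$$c\,m\,(1+x)\leq2B(1+CB+x)\leq2B(1+CB)(1+x),$$
which contradicts~\eqref{eq:m}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor} and Theorem~\ref{thm:A}]
With probability tending to $1$, the class $\varphi_n$ is pseudo-Anosov~\cite{Mah11}. In that case all the manifolds $M_{\varphi_n^k}$ are hyperbolic~\cite{Thu98}. The support of $\mu$ generates $\Mod(\Sigma)$ and contains the identity, so the image of $\varphi_n$ in $\Sp(2g,\F_2)$ equidistributes. By Lemma~\ref{lem:count} below, the probability that $\varphi_n$ fixes no odd spin structure has a limit which is at least $1/4$. For such $\varphi_n$, Lemma~\ref{lem:marking}(1) shows that $M_{\varphi_n}$ has no odd flow. Corollary~\ref{cor} now follows from Theorem~\ref{thm:B}.

In particular, there is a pseudo-Anosov class $\varphi$ which fixes no odd spin structure and satisfies the conclusion of Theorem~\ref{thm:B}. If $k$ is coprime to the order of $\Sp(2g,\F_2)$, then $\varphi$ and $\varphi^k$ generate the same subgroup of $\Sp(2g,\F_2)$. Thus $\varphi^k$ fixes no odd spin structure either, and $M_{\varphi^k}$ carries no Anosov flow.
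\end{proof}

\appendix
\section{Counting fixed spin structures}

\begin{lem}\label{lem:count}
For $g\geq2$, at least a quarter of the elements of $\Sp(2g,\F_2)$ fix no odd quadratic form.
\end{lem}

\begin{proof}
The group acts transitively on odd forms. Fix one of them, $q$. Since
$$\operatorname{Arf}\big(q+\langle y,\cdot\,\rangle\big)=\operatorname{Arf}(q)+q(y),$$
the other odd forms correspond to the non-zero vectors $y$ with $q(y)=0$. Such vectors exist because $g\geq2$. By Witt's theorem, the stabilizer of $q$ acts transitively on them. It has at most two orbits on ordered pairs of distinct ones, which are distinguished by the value of $\langle y,y'\rangle$.

Let $Y$ be the number of odd forms fixed by a uniformly random element of the group. Burnside's lemma gives
$$\mathbb E[Y]=1,\qquad\mathbb E[Y(Y-1)]=1,\qquad\mathbb E[Y(Y-1)(Y-2)]\leq2 .$$
The polynomial
$$(Y-1)(Y-3)(Y-4)=Y(Y-1)(Y-2)-5Y(Y-1)+12Y-12$$
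therefore has expectation at most $-3$. It is non-negative at every positive integer and equals $-12$ at $0$. Hence $-12\,\mathbb P(Y=0)\leq-3$.
\end{proof}

\end{document}
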